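\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{de}[theo]{Definition}
\newtheorem{example}[theo]{Examples}

\newcommand{\gp}{\mathbb{P}}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\title[The valuative Nagata conjecture]{Minimality of Very General Plane Valuations and the Valuative Nagata Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the valuative Nagata conjecture of Galindo, Monserrat and Moyano-Fern\'andez in every characteristic: a very general divisorial or irrational valuation of the projective plane, with any number of Puiseux pairs, is minimal when the inverse of its normalized volume is at least $9$. We also lower this bound to $(m_1+m_2+m_3)^2$, where $m_1=1$, $m_2$ and $m_3$ are the values of the first three centers. When the valuation is not quasi-monomial and its first Puiseux exponent $p/q$ is less than $5$, we compute its Seshadri-type constant, except when the square root of the inverse normalized volume lies in an explicit interval of length at most $1/q$.
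\end{abstract}

\maketitle

\section{Introduction}

Nagata conjectured in 1959 that a plane curve of degree $N$ with multiplicity at least $m$ at $r\geq 10$ very general points satisfies $N>m\sqrt r$ \cite{nag}. A version for valuations was proposed by Dumnicki, Harbourne, K\"uronya, Ro\'e and Szemberg \cite{dhkrs}. For a real valuation $\nu$ centered at a point of $\gp^2$, one considers the supremum $\hmu(\nu)$ of the quotients $\nu(F)/\deg F$, where $F$ runs over the plane curves. Counting conditions gives $\hmu(\nu)\geq \vol(\nu)^{-1/2}$, and $\nu$ is called minimal when equality holds. Conjecture 4.3 of \cite{dhkrs} predicts that very general quasi-monomial valuations with weights $(1,t)$, $t\geq 9$, are minimal.

Galindo, Monserrat and Moyano-Fern\'andez \cite{gmm} extended the prediction to valuations with any number of Puiseux pairs. Write $t(\nu)$ for the inverse of the volume of $\nu$ after giving the maximal ideal the value $1$. Their statement, known as the valuative Nagata conjecture, is that
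\begin{quote}
\emph{a very general divisorial or irrational valuation $\nu$ of $\gp^2$ with $t(\nu)\geq 9$ is minimal.}
\end{quote}
They showed that it implies Nagata's conjecture and that it follows from an interpolation conjecture of Greuel, Lossen and Shustin \cite{gls}. They also gave infinite families of minimal valuations and some asymptotic evidence. Several equivalent formulations appear in \cite{gmmm}.

Nagata's conjecture was proved in 2026 by OpenAI \cite{oai}. In his account of the proof, Tevelev \cite[Theorem C]{tev} showed that very general complex quasi-monomial valuations with rational $t>9$ are minimal. Rollenske \cite{rol} carried this result to other surfaces. Bruce \cite{bru} and Ito \cite{ito} treated surfaces containing a suitable nodal curve, and Ito's work covers all characteristics and weighted Seshadri constants. The valuations in these results are monomial in suitable local coordinates. As far as we know, the conjecture of \cite{gmm} has remained open for general valuations that are not of this kind.

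In this paper we prove that conjecture (Theorem \ref{main}). We also show that the bound $9$ can be lowered. If $m_1\geq m_2\geq\cdots$ are the values of $\nu$ at the maximal ideals of its successive centers, then a very general $\nu$ is minimal as soon as
\[
\Big(\sum_i m_i^2\Big)^{1/2}\geq m_1+m_2+m_3
\]
(Corollary \ref{three}). This is the asymptotic form, for the cluster of centers of a valuation, of the Greuel--Lossen--Shustin conjecture. For instance, $t(\nu)\geq 4$ is enough when the first Puiseux exponent is less than $2$. For valuations with a first Puiseux pair $(q,p)$ such that $p<5q$, we determine $\hmu(\nu)$ unless $\sqrt{t(\nu)}$ lies in an interval of length at most $1/q$ (Theorem \ref{exact}). An example shows that the formula can fail in that interval.

Our proof has two new ingredients. The first one is a comparison: on any polarized surface, the constant $\hmu$ of a very general valuation is at most that of a monomial valuation with the same normalized volume (Theorem \ref{comp}). Together with Tevelev's theorem, this already gives the conjecture over $\mathbb{C}$ for rational $t(\nu)>9$. The second one is needed below $9$, where monomial valuations are often not minimal. We apply the comparison after the blowing-ups of the first Puiseux pair, and we replace the cubic of \cite{oai} with a singular curve of genus one and of small degree which follows those blowing-ups. The passage to the normal cone, the limit of theta functions and the count on a slanted triangle are ideas from \cite{oai}, which we use in the form given to them in \cite{tev}. We prove the versions that we need. We do not settle the stronger prediction of \cite{dhkrs} for quasi-monomial valuations with $8+\frac1{36}\leq t<9$.

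Section \ref{val} collects the facts about valuations that will be used. The comparison with monomial valuations is the subject of Section \ref{mono}. In Section \ref{ell} we construct the curves of genus one and prove the main theorem. Section \ref{appl} derives the remaining results, including an application to nef divisors, and closes with some examples.

\section{Valuations of surfaces and their Seshadri-type constants}
\label{val}

We work over an uncountable algebraically closed field $k$ of any characteristic. The notions in this section also make sense over algebraically closed extensions of $k$. Our references are \cite{cas,fj,gmm,spi}.

Let $S$ be a smooth projective surface. By a \emph{valuation} we always mean a divisorial or irrational real valuation $\nu$ of its function field, trivial on the ground field and centered at a closed point $O_1$. Up to a scalar, $\nu$ is determined by its \emph{centers} $O_1,O_2,\ldots$, where $O_{i+1}$ lies on the exceptional curve $D_i$ of the blowing-up of $O_i$. A center is \emph{satellite} if it lies on two exceptional curves, and \emph{free} otherwise. In the divisorial case the sequence is finite and $\nu$ is a multiple of the order along the last $D_i$. In the irrational case it is infinite, with finitely many free points, and $\nu$ is monomial in the equations of the two exceptional curves through any sufficiently late center.

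The valuation extends to the completed local ring of each center. Let $m_i$ be the value of the maximal ideal of $O_i$, with $m_i=0$ after the last center. Noether's formula says that $\nu(F)=\sum m_ie_i(F)$, where $e_i(F)$ is the multiplicity at $O_i$ of the strict transform of the germ $F$. The volume of $\nu$ is
\[
\vol(\nu)=\lim_{\lambda\to\infty}\frac{2}{\lambda^{2}}\,
\operatorname{length}\big(\cO_{S,O_1}/\{F\mid \nu(F)\geq\lambda\}\big),
\]
and it satisfies $\vol(\nu)^{-1}=\sum m_i^2$. We set
\[
d(\nu):=\Big(\sum_i m_i^2\Big)^{1/2},\qquad t(\nu):=d(\nu)^2/m_1^2 .
\]

\begin{de}
{\rm For an ample divisor $L$ on $S$, put
\[
\hmu_L(\nu):=\sup\{\nu(F)/N\mid N\geq 1,\ 0\neq F\in H^0(S,NL)\}.
\]
One has $\hmu_L(\nu)\geq d(\nu)\sqrt{L^2}$ \cite{bkms}, and $\nu$ is \emph{minimal} if equality holds. For a line $L$ in $\gp^2$ we write $\hmu(\nu)$.}
\end{de}

The \emph{type} of $\nu$ consists of the number $m_1$ and the proximity relations, that is, the list of pairs $(i,j)$ such that $O_j$ lies on the strict transform of $D_i$. The type determines all the $m_i$. Valuations of a fixed type are parametrized by an irreducible variety, obtained by choosing the finitely many free centers one after another \cite{roe}. A property holds for a \emph{very general} valuation of that type if it holds outside a countable union of proper closed subsets of this variety.

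\begin{lem}
\label{semi}
Fix a type, a real number $\mu$, an integer $n\geq1$ and an algebraically closed field $K\supseteq k$. Suppose that for every $N\geq 1$ there is a valuation of $S_K$ of that type which is at most $nN\mu$ on all nonzero elements of $H^0(S_K,nNL)$. Then $\hmu_L(\nu)\leq\mu$ for a very general valuation $\nu$ of $S$ of that type.
\end{lem}

\begin{proof}
The condition $\nu(F)>nN\mu$ is the vanishing of finitely many Taylor coefficients of the pull-back of $F$ at a suitable center. Locally on the parameter variety, these coefficients are linear forms in $F$ with regular coefficients. The existence of a nonzero solution $F\in H^0(S,nNL)$ therefore defines a closed subset, which is compatible with extension of the ground field. By hypothesis it is a proper subset. Outside the union of these subsets we have $\nu(F^n)\leq nN\mu$ for every $N$ and every nonzero $F\in H^0(S,NL)$.
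\end{proof}

Suppose that no free center of $\nu$ comes after a satellite one. Then $\nu$ is \emph{quasi-monomial}: it is monomial, with weights $m_1$ and $m_1t(\nu)$, in some local coordinates at $O_1$. Otherwise, let $O_{s+1}$ be the first free center that comes after a satellite one. Then $O_1,\ldots,O_s$ are the centers of a monomial valuation with coprime integer weights $q$ and $p$, where $2\leq q<p$.

\begin{de}
{\rm In the second case, $(q,p)$ is the \emph{first Puiseux pair} of $\nu$, and $p/q$ is its first Puiseux exponent.}
\end{de}

If we scale such a valuation so that $m_1=q$, then $m_1,\ldots,m_s$ are the integers given by Euclid's algorithm for $p$ and $q$. In particular,
\begin{equation}
\label{euclid}
s\geq 3,\qquad m_s=1,\qquad m_1^2+\cdots+m_s^2=pq .
\end{equation}
Consider also a branch $f=0$ on which two local coordinates have orders $q$ and $p$. It passes through the $s$ centers of the corresponding monomial valuation, with multiplicities $m_1,\ldots,m_s$. Its strict transform is then smooth and meets $D_s$ transversally at a free point. At that point we have
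\begin{equation}
\label{branch}
f=u^{pq}w,
\end{equation}
where $u$ is a local equation of $D_s$ and $(u,w)$ are local coordinates.

\section{Comparison with monomial valuations}
\label{mono}

To take limits in any characteristic, we use the field $K$ of Hahn series in a variable $T$, with coefficients in $k$ and real exponents. It is algebraically closed and complete for the absolute value $|a|=\exp(-\ord_T a)$. The letters $\epsilon$ and $\tau$ will denote elements $T^\rho$ with $\rho>0$, so their real powers are defined, and $\epsilon\to0$ means $\rho\to\infty$. The absolute value serves only to define limits: our valuations are trivial on $K$.

Set $R:=K[[u,w]]$. Limits in $R$ are taken coefficient by coefficient. We start with an inequality of Izumi type, which is known from the theory of skewness in \cite{fj}.

\begin{lem}
\label{izumi}
Let $\nu$ be a valuation centered at $R$, and let $F$ and $G$ be nonzero nonunits without common factor. Denote by $(F\cdot G)$ the length of $R/(F,G)$. Then
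\[
\nu(F)\,\nu(G)\leq d(\nu)^2\,(F\cdot G).
\]
\end{lem}

\begin{proof}
Let $J$ be the ideal generated by the products $F^iG^j$ with $i\nu(F)+j\nu(G)\geq\lambda$. Add the remaining products to $J$ one at a time, in decreasing order of $i+j$. Each step gives a cyclic quotient killed by $F$ and $G$. Hence
\[
\operatorname{length}(R/J)\leq (F\cdot G)\Big(\frac{\lambda^2}{2\nu(F)\nu(G)}+O(\lambda)\Big).
\]
Every element of $J$ has value at least $\lambda$, so $\vol(\nu)\leq (F\cdot G)/(\nu(F)\nu(G))$.
\end{proof}

Fix now a valuation $\nu_0$ centered at $R$ with $\nu_0(u)=1$, and put $\sigma:=d(\nu_0)^2$. Let $\mathcal G$ be the group of $K$-automorphisms of $R$ that preserve the ideal $(u)$. For $\varphi\in\mathcal G$, the valuations $\nu_0$ and $\nu_0\circ\varphi$ have the same type, and the same number of their centers lie on the strict transforms of $u=0$.

\begin{de}
{\rm A finite-dimensional subspace $V\subset R$ is \emph{$\lambda$-bounded} if there exists $\varphi\in\mathcal G$ such that $\nu_0(\varphi(F))\leq\lambda$ for all nonzero $F\in V$.}
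\end{de}

This property is kept when we pass to a subspace, multiply $V$ by a unit, or apply an element of $\mathcal G$. It is also open, in the following sense.

\begin{lem}
\label{open}
Suppose that the spaces $V_\epsilon\subset R$ have bases that converge, as $\epsilon\to0$, to linearly independent elements of a $\lambda$-bounded space. Then $V_\epsilon$ is $\lambda$-bounded for small $\epsilon$.
\end{lem}

\begin{proof}
Take $\varphi$ for the limit space and put $I:=\{F\mid\nu_0(\varphi(F))>\lambda\}$. This ideal contains a power of the maximal ideal. Linear independence modulo $I$ is thus the nonvanishing of a determinant that depends continuously on finitely many coefficients.
\end{proof}

Let $v_\sigma$ be the monomial valuation with $v_\sigma(u)=1$ and $v_\sigma(w)=\sigma$.

\begin{prop}
\label{key}
Let $V\subset R$ be a finite-dimensional subspace. If $v_\sigma(F)\leq\lambda$ for all nonzero $F\in V$, then $V$ is $\lambda$-bounded.
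\end{prop}

\begin{proof}
Let $M$ be the span of the monomials $u^aw^l$ with $a+\sigma l\leq\lambda$. Write a nonzero $F\in M$ as $u^aG$, with $G$ not divisible by $u$, and put $l:=\ord_wG(0,w)$. The monomial $u^aw^l$ occurs in $F$. If $l>0$, Lemma \ref{izumi} applied to $u$ and $G$ gives $\nu_0(G)\leq\sigma l$. The same inequality is clear if $l=0$. Therefore $\nu_0(F)\leq a+\sigma l\leq\lambda$, and $M$ is $\lambda$-bounded.

Choose a basis $\{F_i\}$ of $V$ adapted to the filtration given by $v_\sigma$. Its initial forms are linearly independent and belong to $M$. They are the limits of the series
\[
\epsilon^{-v_\sigma(F_i)}F_i(\epsilon u,\epsilon^\sigma w).
\]
These series form a basis of the image of $V$ by an element of $\mathcal G$, so Lemma \ref{open} applies.
\end{proof}

\begin{theo}
\label{comp}
Let $L$ be an ample divisor on $S$, and let $v$ be a valuation of $S$ which is monomial with weights $(1,t)$, $t\geq 1$, in some local coordinates. Then a very general valuation $\nu$ of any type with $m_1=1$ and $t(\nu)=t$ satisfies $\hmu_L(\nu)\leq\hmu_L(v)$. In particular, if $v$ is minimal, so is $\nu$.
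\end{theo}

\begin{proof}
Use the coordinates of $v$ and a local trivialization of $L$ to regard $H^0(S_K,NL)$ as a subspace of $R$. The valuation $v_t$ is at most $N\hmu_L(v)$ on its nonzero elements, since this is a linear independence condition that holds over $k$. There is a valuation $\nu_0$ of the given type centered at $R$, and a linear change of coordinates gives $\nu_0(u)=1$. Then $\sigma=t$. Proposition \ref{key} provides the valuations required in Lemma \ref{semi}.
\end{proof}

\noindent{\it Remark}. Theorem \ref{comp} extends any minimality result for monomial valuations to all types with the same $t$. This applies to the surfaces studied in \cite{rol}. It also shows that, if the prediction of \cite{dhkrs} for $8+\frac1{36}\leq t<9$ is true, then it is true for valuations of every type.

\section{Minimal valuations given by curves of genus one}
\label{ell}

\subsection{Plane curves of genus one with a prescribed branch}

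For coprime integers $2\leq q<p$, define
\[
c(q,p):=\begin{cases}
p&\text{if } p<2q,\\
2q&\text{if } 2q<p<4q,\\
p/2&\text{if } 4q<p.
\end{cases}
\]
In all three cases $c(q,p)^2\geq pq$. The next lemma realizes a branch with pair $(q,p)$ on a plane curve of degree $\lfloor c(q,p)\rfloor+1$. It is essential for us that the normalization, the marked point and the hyperplane bundle can be prescribed.

\begin{lem}
\label{curve}
Put $n:=\lfloor c(q,p)\rfloor+1$. Let $E$ be an elliptic curve over $K$, let $P\in E$, and let $\cH$ be a line bundle of degree $n$ with $\cH^2\not\cong\cO_E(2nP)$. Then there are sections $X_0,X_1,X_2$ of $\cH$, with $X_0(P)\neq0$, that map $E$ birationally onto a plane curve $\Gamma$ of degree $n$ with the following property. At the image of $P$, the curve $\Gamma$ has only one branch, and two local coordinates have orders $q$ and $p$ on it.
\end{lem}

\begin{proof}
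On $E$, a complete linear system of degree at least two has no base points, and its general member is reduced. A system of degree one consists of a single point. By hypothesis, that point is different from $P$ for the bundles $\cH(-(n-1)P)$ and $\cH^2(-(2n-1)P)$. We shall write $x=X_1/X_0$ and $y=X_2/X_0$.

Assume first that $p<2q$, so $n=p+1$. Take $X_2$ with divisor $pP+Q$, where $Q\neq P$. Since $n-q\geq2$, there is a section $X_1$ of order $q$ at $P$ with $X_1(Q)\neq0$. Take any $X_0$ with $X_0(P)\neq0$. Then $x$ and $y$ have orders $q$ and $p$ at $P$.

Assume now that $p>2q$, so $n>2q$ and $2n>p$. We claim that there are disjoint divisors
\[
Z\in|\cH(-2qP)|,\qquad Z'\in|\cH^2(-pP)|,
\]
which do not contain $P$, and with $Z$ reduced. This is clear if one of the two systems has degree at least two. Otherwise $n=2q+1$ and $p=4q+1$, so $Z$ and $Z'$ are points with $Z'\sim2Z-P$. They are different because $Z\neq P$.

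Let $X_2\in H^0(\cH)$ have divisor $2qP+Z$, and let $Y\in H^0(\cH^2)$ have divisor $pP+Z'$. The bundle $\cH(-(q+1)P-Z)$ has degree $q-1>0$, so its $H^1$ vanishes. We can therefore find $X_1\in H^0(\cH)$, of order exactly $q$ at $P$, such that $X_1^2=-Y$ at the points of $Z$. Note that $X_1$ does not vanish at those points. The section $Y+X_1^2$ vanishes on $Z$ and has order $2q$ at $P$. Hence
\[
X_0:=(Y+X_1^2)/X_2
\]
is a regular section of $\cH$ with $X_0(P)\neq0$. The functions $x$ and $y-x^2=Y/X_0^2$ have orders $q$ and $p$ at $P$.

In both cases $P$ is the only common zero of $X_1$ and $X_2$. So $(X_0:X_1:X_2)$ is a morphism, and $P$ is the only preimage of $(1:0:0)$. It follows that the image $\Gamma$ has a single branch at that point. It also follows that the degree of $E\to\Gamma$ is the ramification index at $P$ of the map to the normalization of $\Gamma$. This index divides $q$ and $p$, so it equals one.
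\end{proof}

\subsection{Two bounded spaces}
\label{two}

In this subsection we fix integers $n,N\geq1$ and $0\leq e<n^2$, and a real number $d\geq n$. We assume that the valuation $\nu_0$ of Section \ref{mono} satisfies $\sigma=d^2-e$. Put
\[
\lambda:=nNd,\qquad \alpha:=n(d-n),\qquad\beta:=nd,\qquad z:=1+u,
\]
and consider the set of lattice points
\[
\Delta:=\{(i,j)\in\mathbb{Z}^2\mid 0\leq j\leq N,\ (N-j)\alpha\leq i\leq(N-j)\beta\}.
\]

\begin{lem}
\label{triangle}
The space $W\subset R$ spanned by the elements $z^i(u^ew)^j$, $(i,j)\in\Delta$, is $\lambda$-bounded.
\end{lem}

\begin{proof}
The interval $[\alpha,\beta]$ has length $n^2$, so it contains $e+1$ consecutive integers. Hence there is a Laurent polynomial $h(z)$, with exponents in $[\alpha,\beta]$, such that $h\equiv1$ modulo $u^{e+1}$. Set
\[
\eta:=u^ew+h(z),\qquad w':=(\eta-1)/u^e=w+(h-1)/u^e .
\]
The substitution $(u,w)\mapsto(u,w')$ belongs to $\mathcal G$. Expanding $z^i(\eta-h)^j$, we see that $W$ lies in the span of the monomials $z^i\eta^j$, $(i,j)\in\Delta$.

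Let $F=\sum_i z^iF_i(\eta)$ be a nonzero element of that span. Let $l$ be the largest integer such that $(\eta-1)^l$ divides every $F_i$. A nonzero $F_i$ has two exponents $j_1$ and $j_2$ with $j_2-j_1\geq l$, and $(i,j_1),(i,j_2)\in\Delta$. Therefore
\[
i\leq(N-j_2)\beta\leq(N-l)\beta
\]
and
\[
i\geq(N-j_1)\alpha\geq(N-j_2+l)\alpha\geq(i/\beta+l)\alpha .
\]
The last inequality gives $i\geq ld(d-n)$. So all the exponents $i$ that occur in $F$ lie in an interval of length
\[
(N-l)nd-ld(d-n)=\lambda-ld^2 .
\]

Write $F\equiv(\eta-1)^lg(z)$ modulo $(\eta-1)^{l+1}$. The Laurent polynomial $g$ is nonzero and has exponents in that interval. Its order $a$ at $z=1$ is thus at most $\lambda-ld^2$. Since $\eta-1=u^ew'$, the monomial $u^{a+el}(w')^l$ occurs in the expansion of $F$ in $u$ and $w'$. Its weight for $(1,\sigma)$ is
\[
a+el+\sigma l=a+ld^2\leq\lambda .
\]
We conclude by Proposition \ref{key}, applied in the coordinates $(u,w')$.
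\end{proof}

We next approximate $W$ with theta functions. We recall the facts about Tate curves that we need \cite[Chapter 5]{fvp}. The quotient $E_\tau=K^*/\tau^{\mathbb Z}$ is an elliptic curve, and $u=z-1$ is a formal parameter at the class $P$ of $1$. For $\gamma\in K^*$, the multiplier $\gamma z^{-n}$ defines a line bundle of degree $n$ on $E_\tau$. The sections of its $r$-th power are the Laurent series, convergent on $K^*$, that satisfy
\[
g(\tau z)=(\gamma z^{-n})^r g(z).
\]
The multiplier $-z^{-1}$ gives $\cO(P)$. Two multipliers of the same degree give isomorphic bundles exactly when their quotient lies in $\tau^{\mathbb Z}$.

Fix $\zeta\in k^*$ with $\zeta^2\neq1$, and let $\cH_\tau$ be the bundle with multiplier $\zeta\tau^{d-n}z^{-n}$. As $\zeta^2\tau^{2(d-n)}\notin\tau^{\mathbb Z}$, we have
\begin{equation}
\label{nontors}
\cH_\tau^2\not\cong\cO(2nP).
\end{equation}
We regard $\Theta_r(\tau):=H^0(E_\tau,\cH_\tau^r)$ as a subspace of $K[[u]]$.

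\begin{lem}
\label{theta}
For small $\tau$, the space
\[
U(\tau):=\bigoplus_{j=0}^N(u^ew)^j\,\Theta_{n(N-j)}(\tau)
\]
is $\lambda$-bounded.
\end{lem}

\begin{proof}
We have $\Theta_0(\tau)=K$. For $r\geq1$, a series $\sum a_iz^i$ belongs to $\Theta_r(\tau)$ exactly when $a_{i+rn}=\zeta^{-r}\tau^{i-r(d-n)}a_i$ for all $i$. A basis is therefore formed by the series
\[
\theta_i=\sum_{l\in\mathbb Z}\zeta^{-rl}\,\tau^{\,l\delta_i+rn\,l(l-1)/2}\,z^{i+rnl},
\qquad \delta_i:=i-r(d-n),
\]
where $i$ runs over the $rn$ integers with $0\leq\delta_i<rn$. The exponent of $\tau$ is positive except when $l=0$, or when $l=1$ and $\delta_i=0$. It tends to infinity with $|l|$. Moreover, the coefficients of the powers of $z$ as series in $u$ have absolute value at most one.

Consequently, as $\tau\to0$, the series $\theta_i$ tends to $z^i$ if $\delta_i>0$, and to $z^i+\zeta^{-r}z^{i+rn}$ if $\delta_i=0$. These limits are linearly independent and have exponents in $[r(d-n),rd]$. For $r=n(N-j)$, this interval is $[(N-j)\alpha,(N-j)\beta]$. So $U(\tau)$ has a basis that converges to linearly independent elements of $W$, and Lemmas \ref{open} and \ref{triangle} apply.
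\end{proof}

\subsection{The main theorem}

Part (a) of the following result is the valuative Nagata conjecture.

\begin{theo}
\label{main}
Let $\nu$ be a very general divisorial or irrational valuation of $\gp^2$.
\begin{itemize}
\item[(a)] If $t(\nu)\geq9$, then $\nu$ is minimal.
\item[(b)] Suppose that $\nu$ has first Puiseux pair $(q,p)$, and scale it so that $m_1=q$. If $d(\nu)\geq\lfloor c(q,p)\rfloor+1$, then $\nu$ is minimal.
\end{itemize}
\end{theo}

\begin{proof}
We prove both parts together. In case (a), scale $\nu$ so that $m_1=1$, and set $s=0$, $e=0$ and $n=3$. In case (b), let $s$ be as in (\ref{euclid}), and set $e=pq$ and $n=\lfloor c(q,p)\rfloor+1$. In both cases $e<n^2$ and $d:=d(\nu)\geq n$. Fix $N\geq1$. By Lemma \ref{semi}, it is enough to find a valuation of $\gp^2_K$, of the type of $\nu$, which is at most $\lambda=nNd$ on the nonzero forms of degree $nN$.

Take any valuation of $\gp^2_K$ of that type, and identify the completed local ring of its center $O_{s+1}$ with $R$. In case (a) we choose $u$ of value $1$. In case (b) we choose as $u$ an equation of $D_s$, whose value is $m_s=1$. We obtain a valuation $\nu_0$ centered at $R$ with
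\[
\nu_0(u)=1,\qquad d(\nu_0)^2=\sum_{i>s}m_i^2=d^2-e .
\]
Thus Subsection \ref{two} applies, and we can fix $\tau$ such that $U(\tau)$ is $\lambda$-bounded.

Map $E_\tau$ birationally onto a plane curve $\Gamma$ of degree $n$ by sections $X_0,X_1,X_2$ of $\cH_\tau$ with $X_0(P)\neq0$. In case (a) we use the embedding as a cubic. In case (b) we use Lemma \ref{curve}, which is allowed by (\ref{nontors}). Let $f$ be the equation of $\Gamma$ in the affine chart $X_0\neq0$.

Blow up the first $s$ infinitely near points of $\Gamma$ at the image of $P$, and let $O'$ be the point of the strict transform that corresponds to $P$. At $O'$ there are formal coordinates $(u,w)$ with $f=u^ew$. This is clear in case (a), and it is (\ref{branch}) in case (b), where $u=0$ is the last exceptional curve. After multiplying $u$ by a unit and redefining $w$ as $f/u^e$, we may assume that $u$ restricts to $z-1$ on the strict transform $w=0$.

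These coordinates identify the space $V$ of polynomials of degree at most $nN$ with a subspace of $R$. We claim that $V$ is $\lambda$-bounded. The filtration by powers of $f$ gives a basis of $V$ of the form $\{f^jG_{j,i}\}$, $0\leq j\leq N$. Here $\deg G_{j,i}\leq n(N-j)$ and, for each $j$, the restrictions of the $G_{j,i}$ to $\Gamma$ are linearly independent. Substitute $\epsilon w$ for $w$, and divide $f^jG_{j,i}$ by $\epsilon^j$. As $\epsilon\to0$, we get the linearly independent limits
\[
(u^ew)^j\,G_{j,i}(u,0).
\]
View $X_0\in\Theta_1(\tau)$ as a unit of $K[[u]]$. Then $G_{j,i}(u,0)\in X_0^{-n(N-j)}\Theta_{n(N-j)}(\tau)$, so the limits belong to
\[
X_0^{-nN}\bigoplus_{j=0}^N\big(u^eX_0^{n}w\big)^j\,\Theta_{n(N-j)}(\tau).
\]
Up to the unit $X_0^{-nN}$, this is the image of $U(\tau)$ by the element $(u,w)\mapsto(u,X_0^nw)$ of $\mathcal G$. So it is $\lambda$-bounded. By Lemma \ref{open}, the image of $V$ by $w\mapsto\epsilon w$ is $\lambda$-bounded for small $\epsilon$, and the claim follows.

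Choose $\varphi\in\mathcal G$ such that $\nu_0\circ\varphi$ is at most $\lambda$ on $V\setminus\{0\}$. This valuation is centered at $O'$, so it defines a valuation of $\gp^2_K$. Its centers are the $s$ points that we blew up, followed by the centers of $\nu_0\circ\varphi$. The first $s$ have the proximity relations prescribed by $(q,p)$. The later ones have the same proximity relations as those of $\nu_0$, including the relations with the last exceptional curve $u=0$ in case (b), because $\varphi\in\mathcal G$. The value of $u$ is still $1$. Hence this valuation has the type of $\nu$, as required.
\end{proof}

\section{Seshadri-type constants and nef divisors}
\label{appl}

\subsection{Constants of very general valuations}

The conjecture of Greuel, Lossen and Shustin (see \cite[Conjecture 4.1]{dhkrs}) concerns plane curves through a general cluster. It predicts the expected dimension once the degree exceeds the sum of the three largest multiplicities. Theorem \ref{main} gives the corresponding bound for minimality.

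\begin{cor}
\label{three}
A very general valuation $\nu$ of $\gp^2$ with $d(\nu)\geq m_1+m_2+m_3$ is minimal.
\end{cor}

\begin{proof}
If $m_1=m_2=m_3$, the hypothesis says that $t(\nu)\geq9$, and Theorem \ref{main}(a) applies. This covers the quasi-monomial valuations with $t(\nu)\geq3$ and the valuations with first Puiseux exponent greater than $3$.

Let $\nu$ be quasi-monomial with $m_1=1$ and $t=t(\nu)<3$. If $t=1$, it is the multiplicity at a point, which is minimal. If $t>1$, then $m_1+m_2+m_3\geq t>\sqrt t$, and the hypothesis fails.

Finally, let $\nu$ have first Puiseux pair $(q,p)$ with $p<3q$, and let $m_1=q$. If $p>2q$, then $m_1+m_2+m_3=p\geq2q+1$. If $p<2q$, then $m_1+m_2=p$ and $m_3\geq1$. In both cases $d(\nu)\geq c(q,p)+1$, and Theorem \ref{main}(b) applies.
\end{proof}

For $p<5q$, the bound in Theorem \ref{main}(b) is within one unit of the best possible.

\begin{theo}
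\label{exact}
Let $\nu$ be a very general valuation of $\gp^2$ with first Puiseux pair $(q,p)$, where $p<5q$. Scale it so that $m_1=q$, and put $c=c(q,p)$. Then
\[
\hmu(\nu)=\begin{cases}
c&\text{if } d(\nu)\leq c,\\
d(\nu)&\text{if } d(\nu)\geq\lfloor c\rfloor+1 .
\end{cases}
\]
\end{theo}

\begin{proof}
The second case is Theorem \ref{main}(b). For the first one we use a supraminimal curve, as in \cite{dhkrs,gmm}. We may assume that no line passes through $O_1$, $O_2$ and $O_3$.

If $p<4q$, let $C$ be the line through $O_1$ and $O_2$. Then $\nu(C)=m_1+m_2=\min\{p,2q\}$. If $4q<p<5q$, the points $O_1,\ldots,O_5$ are free and $O_6$ is satellite. Let $C$ be the conic through the first five, which is smooth. Then $\nu(C)=4q+(p-4q)=p$. In both cases $\nu(C)=c\deg C$.

For any other irreducible curve $F$ through $O_1$, Lemma \ref{izumi} (whose proof is valid over $k$) and B\'ezout's theorem give
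\[
\nu(F)\leq\frac{d(\nu)^2\deg F\deg C}{\nu(C)}=\frac{d(\nu)^2}{c}\deg F\leq c\deg F .
\]
Factoring an arbitrary curve, we obtain $\hmu(\nu)=c$.
\end{proof}

\subsection{Nef divisors of self-intersection zero}

Minimal valuations also give information about ordinary points.

\begin{cor}
\label{nef}
Let $m_1,\ldots,m_r$ be the values of a divisorial valuation whose type satisfies one of the hypotheses of Theorem \ref{main} or Corollary \ref{three}, and put $d=(\sum m_i^2)^{1/2}$. On the blowing-up of $\gp^2$ at $r$ very general points, let $H$ be the pull-back of a line and $B_1,\ldots,B_r$ the exceptional curves. Then $dH-\sum m_iB_i$ is nef and has self-intersection zero.
\end{cor}

\begin{proof}
The class is positive on the curves $B_i$. Any other irreducible curve has class $NH-\sum a_iB_i$ with $N\geq1$ and $a_i\geq0$. Blowing-ups at distinct points are dense in the irreducible family of all iterated blowing-ups of $r$ points \cite{kle,roe}. By semicontinuity, that class is effective on every member of the family.

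Consider the member given by the centers of a minimal valuation $\nu$ of our type. There $B_i$ becomes the total transform of $D_i$, which has value $m_i$. So there is a form $F\neq0$ of degree $N$ with $\sum a_im_i\leq\nu(F)\leq Nd$.
\end{proof}

\subsection{Examples}

The first example below has two Puiseux pairs, the second gives irrational nef classes, and the third concerns the interval left out in Theorem \ref{exact}.

\begin{example}
{\rm (1) Let $\nu$ be a very general divisorial valuation whose values are $4,2,2$ followed by $r\geq2$ ones. Its satellite centers are $O_3$ and $O_5$. Its first Puiseux pair is $(2,3)$, and $d(\nu)^2=24+r$. Theorem \ref{exact}, applied to $\nu/2$, gives $\hmu(\nu)=6$ for $r\leq12$ and $\hmu(\nu)=\sqrt{24+r}$ for $r\geq40$. The condition $t(\nu)\geq9$ would require $r\geq120$.

\smallskip
(2) Take the pair $(q,q+1)$, followed only by free centers. The values are $q$ followed by $r$ ones. By Corollary \ref{nef}, the class
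\[
\sqrt{q^2+r}\,H-qB_1-B_2-\cdots-B_{r+1}
\]
is nef for all $q\geq2$ and $r\geq4q+4$. For $q=2$ and $r=13$ we get an irrational nef ray on the blowing-up of the plane at fourteen very general points. Here $t(\nu)=17/4$, a value for which no quasi-monomial valuation is minimal, since a conic has value at least $17/4>\sqrt{17}$.

\smallskip
(3) Take the pair $(2,3)$, followed by six free centers. The values are $2$ followed by eight ones, so $c=3<d(\nu)=\sqrt{12}<4$. Virtual multiplicity three at $O_1$ and one at $O_2,\ldots,O_9$ impose at most $14$ conditions on the $15$-dimensional space of quartics. Hence some quartic has value at least $14$, and
\[
\hmu(\nu)\geq7/2>\max\{c,d(\nu)\}.
\]
Thus the interval excluded in Theorem \ref{exact} cannot be removed in general.}
\end{example}

\end{document}
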